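\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\caL}{\mathcal{L}}
\newcommand{\caP}{\mathcal{P}}
\newcommand{\caK}{\mathcal{K}}
\newcommand{\oP}{\overline{\mathcal{P}}}
\newcommand{\oK}{\overline{\mathcal{K}}}
\newcommand{\oA}{\overline{A}}
\newcommand{\Cor}{\mathrm{Cor}}
\newcommand{\Li}{\mathrm{Li}}
\newcommand{\QLi}{\mathrm{QLi}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\coLie}{\mathrm{coLie}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Rel}{\mathrm{Rel}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\MTM}{\mathsf{MTM}}
\newcommand{\spe}{\mathrm{sp}}

\title{On the $K(\pi,1)$-conjecture for Tate motives in characteristic zero}
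\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the bar construction on the rational motivic cochain algebra of any field of characteristic zero has no cohomology in degree $i>0$ and weight $n<6(i+1)$. In particular the $K(\pi,1)$-conjecture for mixed Tate motives holds over such a field up to weight $11$. If the field satisfies Beilinson--Soul\'e vanishing, it follows that extensions of mixed Tate motives compute its rational $K$-groups up to $K_{20}$. The proof combines the rank filtration of $K$-theory with a vanishing theorem, valid in all weights, for the cohomology of the Lie coalgebra of multiple polylogarithms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with the $K(\pi,1)$-conjecture for rational mixed Tate motives over an arbitrary field of characteristic zero. We prove it up to weight $11$, and in each higher weight $n$ we confine a possible failure to the degrees $i\le n/6-1$. The Beilinson--Soul\'e vanishing conjecture is not assumed. We do not prove the whole $K(\pi,1)$-conjecture: the first case which we leave open is degree $1$ in weight $12$.

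We begin by recalling the problem. The motivic complexes of a field $F$ form a commutative dga $A(F)$ with an additional grading by weight, and modules over it model triangulated Tate motives over $F$. Bloch and Kriz \cite{BK} defined an abelian category $\MTM(F)$ as the category of graded comodules over the zeroth cohomology of the bar construction $B(F)$ of such an algebra. One expects Beilinson's formula
\begin{equation}\label{beilinson}
\Ext^j_{\MTM(F)}(\Q(0),\Q(n))\cong K^{(n)}_{2n-j}(F)_\Q
\end{equation}
to hold \cite{BD}. This amounts to saying that $B(F)$ has no cohomology outside degree $0$, see \cite[Part IV]{KM}. In negative degrees this is the Beilinson--Soul\'e conjecture. By the $K(\pi,1)$-conjecture we mean the statement in positive degrees.

Both statements hold for number fields, because Borel's computation \cite{borel} shows that these have no motivic cohomology above degree $1$, see \cite{levine.van}, \cite{DG}. For general fields the closest results compare $K$-theory with complexes of polylogarithms. Beyond Milnor $K$-theory and the Bloch group these are the theorem of Bolbachan \cite{bolbachan} on $K^{(n)}_{n+1}$ and the theorem of Kupers, Rudenko and Sierra \cite{KRS1} in weight $3$. We do not know of a result in the literature which establishes the conjecture for all fields in some weight larger than $3$.

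Our proof has two parts. The first shows that, after dividing $A(F)$ by the units of $F$, every cohomology class of degree at least $2$ becomes decomposable. On bundles of rank less than $n$ the $n$-th component of the Chern character is a polynomial in lower Chern classes. On the other hand, by a theorem of Galatius, Kupers and Randal-Williams \cite{GKRW}, the steps of rank at least $n$ in Rognes' filtration \cite{rognes} do not contribute to rational $K$-theory below degree $2n-1$. The contribution in degree $2n-1$ is identified with polylogarithms following \cite{CRR} and \cite{KRS1}.

This reduces the conjecture, roughly, to the vanishing in degrees $\ge3$ of the cohomology of the Lie coalgebra $\oP$ of multiple polylogarithms modulo weight one. Goncharov's freeness conjecture \cite{gon.free} predicts that $\oP$ is even cofree. The known arguments in this direction, as in \cite{CGRR}, use distribution relations and therefore extract roots of the arguments. These roots are not available in a general field.

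The second part gives a substitute which needs no roots. We attach to a polylogarithm a rational number, its {\em slope}, and we degenerate $\oP$ into a direct sum of Lie coalgebras, one for each slope. Each of them has cohomological dimension at most one. A cohomology class of degree $p$ therefore needs $p$ different slopes. Rudenko's theorem on depth reduction \cite{rudenko} and a formula of Zagier imply that only one slope occurs in weights $\le3$ and only two occur in weights $\le5$. So a class of degree $p\ge2$ has weight at least $2+4+6(p-2)=6(p-1)$. For $p=3$ this gives the weight $12$.

\section{Statement of the main results}

Let $F$ be a field of characteristic zero. We let $A(F)=\bigoplus_{n\ge0}A(F)(n)$ be the motivic algebra of $F$, so that $H^j(A(F)(n))=H^j(F,\Q(n))=K^{(n)}_{2n-j}(F)_\Q$. We set $B(F)=\Q\otimes^{\mathbf L}_{A(F)}\Q$. We denote by $L_n(F)$ the weight $n$ part of the derived indecomposables of $A(F)$, shifted so that $\caL_n(F)=H^0(L_n(F))$ is the weight $n$ part of the motivic Lie coalgebra. Finally $\caP_n(F)\subset\caL_n(F)$ is the subspace spanned by the motivic multiple polylogarithms. Details are given in section (\ref{prelim}).

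\begin{theorem}\label{main}
If $i>0$ and $n<6(i+1)$ then
$$H^i(L_n(F))=0\qquad\text{and}\qquad H^i(B(F)(n))=0.$$
In particular $B(F)$ has no cohomology in positive degrees in weights $n\le11$. Moreover $\caL_n(F)=\caP_n(F)$ for $n\le5$.
\end{theorem}

The proof is given at the end of section (\ref{induction}). The theorem has the following consequence for Beilinson's formula, which is proved in the same place.

\begin{theorem}\label{ext}
Suppose that $H^j(F,\Q(n))=0$ for $j\le0$ and $n>0$. Then the canonical map
$$\Ext^j_{\MTM(F)}(\Q(0),\Q(n))\to K^{(n)}_{2n-j}(F)_\Q$$
is an isomorphism if $n\le11$ or if $j\ge n-8$. In particular
$$K_q(F)_\Q\cong\bigoplus_n\Ext^{2n-q}_{\MTM(F)}(\Q(0),\Q(n))\qquad\text{for }q\le20.$$
\end{theorem}

The spaces $\caP_n(F)$ form a Lie coalgebra. We write $\oP(F)$ for its quotient by $\caP_1(F)$, and $H^p(\oP(F))_n$ for the weight $n$ part of the Chevalley--Eilenberg cohomology.

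\begin{theorem}\label{polylog}
We have $H^p(\oP(F))_n=0$ for $n<6(p-1)$.
\end{theorem}

The proof is given at the end of section (\ref{slopes}).

\section{Preliminaries and notation}\label{prelim}

All coefficients are rational, and all tensor products of complexes are derived. By a {\em ring} we mean a domain which is a filtered colimit of smooth $\Q$-algebras and whose cardinality is below a fixed bound. We do not distinguish between a ring and its spectrum.

For a ring $R$ the motivic complexes form a weight graded $E_\infty$-algebra $A(R)$ with $A(R)(0)\simeq\Q$. It is functorial in $R$, and there is a natural equivalence of $E_\infty$-algebras
\begin{equation}\label{chern}
K(R)_\Q\simeq\bigoplus_{n\ge0}A(R)(n)[2n],
\end{equation}
see \cite[Section 14.2]{CD} and \cite{spitzweck.per}.

For an augmented $E_\infty$-algebra $C$ we write $\Ind(C)$ for its derived indecomposables. There is a natural map of complexes $C\to\Ind(C)$, and $\Ind$ preserves homotopy pushouts. We set
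$$L_n(R)=\Ind(A(R))(n)[1],\qquad\caL_n(R)=H^0(L_n(R)).$$
The algebra $A(R)$ has a minimal model $\Sym(E)$, that is, a free model with decomposable differential. It is constructed by induction on the weight, so no connectivity is needed. We have $E(n)^j=H^{j-1}(L_n(R))$. The quadratic part of the differential makes $H^*(L(R))$ a graded Lie coalgebra, naturally in $R$. The cohomology of the bar construction is the free graded commutative algebra on $H^*(L(R))$.

For a vector space $V$ we let $\coLie(V)$ be the cofree conilpotent Lie coalgebra on $V$. It is spanned by the non-empty words $[v_1|\cdots|v_r]$ modulo shuffle products, and its cobracket is deconcatenation.

Let $U$ be the complement of a finite set $S$ of disjoint sections of $\A^1_R$. By localization $A(U)\otimes_{A(R)}\Q$ has cohomology $\Q\oplus\Q^S[-1]$, with $\Q^S$ in weight $1$. So there is an exact triangle
\begin{equation}\label{line}
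L_n(R)\to L_n(U)\to\coLie_n(\Q^S)
\end{equation}
whose last term sits in degree $0$.

We denote by $\Conf_r$ the variety of $r$ distinct points of $\A^1_\Q$. A {\em configuration variety} is a product of varieties $\Conf_r$ and $M_{0,r}$ over $\Q$. If $X$ is a configuration variety, then by (\ref{line}) and \cite{borel} the complex $L(X)$ is concentrated in degree $0$, and $\caL(X)$ is the Lie coalgebra of the category of mixed Tate motives over $X$, see \cite{levine.pi1}. The Hodge realization is injective on $\caL(X)$. Indeed, an element of lowest weight $n$ in the kernel has zero cobracket, so it lies in $H^1(X,\Q(n))$. This group is $\mathcal O(X)^\times_\Q$ or $K_{2n-1}(\Q)_\Q$, and the regulator is injective on it.

Motivic fundamental groups of punctured lines give Goncharov's motivic correlators, which are elements of $\caL(\Conf_r)$, see \cite{DG}, \cite{gon.cor}, \cite{levine.pi1}. A tuple $(x_0,\ldots,x_n)\in F^{n+1}$ with $r$ distinct values determines an $F$-point of $\Conf_r$. By pullback we obtain
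$$\Cor(x_0,\ldots,x_n)\in\caL_n(F).$$
We use the conventions of \cite{CMRR}. Thus $\Cor(x_0,x_1)$ is the class of $x_1-x_0$ in $F^\times_\Q$, or zero if $x_0=x_1$. Correlators are invariant under cyclic permutations and translations. For $n\ge2$ they are invariant under scaling, and $\Cor(0,\ldots,0,x)=0$. With indices modulo $n+1$ the cobracket is
\begin{equation}\label{cobracket}
\delta\,\Cor(x_0,\ldots,x_n)=\sum_{j=0}^n\sum_{i=1}^{n-1}\Cor(x_j,\ldots,x_{j+i})\wedge\Cor(x_j,x_{j+i+1},\ldots,x_{j+n}).
\end{equation}
The iterated integral $I(a;x_1,\ldots,x_n;b)$ has the class
$$\Cor(x_1,\ldots,x_n,b)-\Cor(a,x_1,\ldots,x_n).$$

We define $\caP_n(F)$ as the span of the correlators of weight $n$. By \cite[Corollary B]{KRS2} every framed mixed Tate motive over $\Q$ is a linear combination of multiple polylogarithms, so $\caL(\Q)=\caP(\Q)$. It follows from (\ref{line}), by induction on $r$, that $\caL(\Conf_r)$ is spanned by $\caL(\Q)$ and correlators. Hence every $F$-point of $\Conf_r$ maps $\caL(\Conf_r)$ into $\caP(F)$.

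\section{Functional equations}\label{equations}

We need some classical identities between polylogarithms as identities in $\caL(F)$. The usual proof of such an identity uses that an element of $\caL(F(t))$ with zero cobracket is constant. Without the Beilinson--Soul\'e conjecture we do not know this. We therefore only use families whose singularities are rational points. In this section $n\ge2$.

\begin{lemma}\label{special}
For $a\in\PP^1(F)$ there is a retraction $\spe_a\colon\caL_n(F(t))\to\caL_n(F)$ with the following properties.
\begin{enumerate}
\item Let $\xi\in\caL_n(M_{0,r})$. Let $f$ be an $F(t)$-point of $M_{0,r}$ whose limit $z$ at $a$ lies in the stratum $Z$ of $\overline M_{0,r}$. Then $\spe_a(f^*\xi)=z^*\xi_Z$, where $\xi_Z\in\caL_n(Z)$ is the element whose Hodge realization is the limit along $Z$ of that of $\xi$.
\item If $x_0,\ldots,x_n\in F(t)$ are regular at $a$ and their values are not all equal, then $\spe_a\Cor(x_0,\ldots,x_n)=\Cor(x_0(a),\ldots,x_n(a))$.
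\end{enumerate}
\end{lemma}

\begin{proof}
Let $i$ and $j$ be the inclusions of the closed and the generic point of the local scheme of $\PP^1_F$ at $a$. The algebra $A(F(t))$ maps to $A_a=\bigoplus_m\mathbf R\Gamma(F,i^*j_*\Q(m))$. By purity $A_a$ is free over $A(F)$ on the class of a uniformizer, which has weight $1$. So $A_a$ and $A(F)$ have the same indecomposables in weight $n$. This defines $\spe_a$.

The same construction for the inclusions of $Z$ and $M_{0,r}$ into $\overline M_{0,r}$ gives an algebra $A_Z$. It is free over $A(Z)$ on the classes of equations of the boundary divisors through $Z$. This defines $\xi_Z$. Base change along $f$ gives a map $A_Z\to A_a$ which is compatible with $f^*$ and $z^*$. This proves (1).

In (2) we may assume that there are at least three distinct $x_i$, since otherwise the correlator is constant by affine invariance. Then it is pulled back from some $M_{0,r}$. By (1) the claim is an identity on the configuration variety $Z$, so it can be checked in the Hodge realization. There it is the continuity of correlators, see \cite{malkin} and \cite{CMRR}.
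\end{proof}

Every non-zero correlator of weight $n$ satisfies the hypothesis of (2) after an affine transformation. Note also that an identity between correlators with independent variables as parameters can be specialized to parameters $a_i\in F$: substitute $a_i+t_i$, and let the $t_i$ tend to $0$ one after the other.

We call an element of $\caL_n(F(t))$ {\em split} if it is given as the restriction of an element $\xi\in\caL_n(\A^1_F\setminus S)$ for a finite set $S\subset F$. For example, a correlator is split if the non-zero differences of its entries have all their zeros and poles in $\PP^1(F)$. The {\em symbol} of $\xi$ is its image in $\coLie_n(\Q^S)$ under (\ref{line}). We identify $\Q^S$ with the divisors of degree zero on $S\cup\{\infty\}$. The symbol is determined by the iterated cobracket, so for polylogarithms it is the usual symbol with respect to $t$. In particular, up to a sign depending only on $n$, a split correlator $\Cor(a_1,\ldots,a_n,\varphi(t))$ with $a_i\in F$ has the symbol
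$$[\,\mathrm{div}(\varphi-a_1)\,|\cdots|\,\mathrm{div}(\varphi-a_n)\,].$$

\begin{lemma}\label{split}
If $\xi$ is split and has zero symbol, then $\xi=\spe_a(\xi)$ for every $a\in\PP^1(F)$.
\end{lemma}

\begin{proof}
By (\ref{line}) the element $\xi$ comes from $\caL_n(F)$.
\end{proof}

For $x\in F$ we write $[x]$ for the divisor $(x)-(\infty)$. We extend $\Cor$ multilinearly to divisors of degree zero on $\PP^1(F)$, in such a way that an entry $[x]$ stands for $x$.

\begin{lemma}\label{projection}
\begin{enumerate}
\item For fixed $Y$ the map $[D_1|\cdots|D_n]\mapsto\Cor(D_1,\ldots,D_n,Y)$ vanishes on shuffle products.
\item Let $\varphi\in F(t)$ be non-constant. Suppose that all points lying over $\infty$ or over the support of one of the $D_i$ are rational. Then
$$\Cor(\varphi^*D_1,\ldots,\varphi^*D_n,Y)=\Cor(D_1,\ldots,D_n,\varphi_*Y).$$
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) take $Y=[t]$. The resulting element is split, has zero symbol, and has zero specialization at $\infty$. So it vanishes by lemma (\ref{split}), and so do its specializations.

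For (2) consider $\Cor(\varphi^*D_1,\ldots,\varphi^*D_n,t)-\Cor(D_1,\ldots,D_n,\varphi(t))$. It is split with zero symbol, so it has the same specialization at all points of $\PP^1(F)$. The claim follows because $Y$ has degree zero.
\end{proof}

Let $\caP_n^k\subset\caP_n(F)$ be the span of the correlators having $k$ cyclically consecutive equal entries. By translation these entries can be taken to be zero. This is a decreasing filtration with $\caP^0_n=\caP^1_n=\caP_n(F)$ and $\caP^n_n=0$. By lemma (\ref{special}) it is preserved by specialization.

A {\em letter} is a pair $(a,m)$ with $a\in F^\times$ and $m\ge1$. A non-empty word $U=(a_1,m_1)\cdots(a_r,m_r)$ has {\em length} $r$ and {\em degree} $d=\sum m_i$. We associate to it the sequence
$$(x_0,\ldots,x_d)=(1,0^{m_1-1},a_1,0^{m_2-1},a_1a_2,\ldots,0^{m_r-1},a_1\cdots a_r),$$
where $0^m$ is a string of $m$ zeros. For $k\ge1$ we set
\begin{align*}
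C_k(U)&=\Cor(0^k,x_0,\ldots,x_d),\\
\Li_k(U)&=(-1)^r\bigl(C_k(U)-\Cor(0^{k+1},x_0,\ldots,x_{d-1})\bigr).
\end{align*}
The second element is the class of $(-1)^rI(0;0^k,x_0,\ldots,x_{d-1};x_d)$. Both lie in $\caP^k_{d+k}$, and they agree up to the sign $(-1)^r$ modulo $\caP^{k+1}_{d+k}$. Suppose that the $a_i$ lie in $F(t)$, that they are regular at $a$, and that one of them vanishes there. Then $x_d(a)=0$, and cyclic symmetry gives
\begin{equation}\label{vanish}
\spe_a\Li_k(U)=0.
\end{equation}

We write $U*U'$ for the quasi-shuffle product of two words. It is the sum of the shuffles and of shorter words in which letters $(a,m)$ and $(a',m')$ are merged to $(aa',m+m')$.

\begin{lemma}\label{stuffle}
We have $\Li_k(U*U')=0$.
\end{lemma}

\begin{proof}
By specialization we may assume that the first components of all letters are independent variables over $\Q$. The corresponding analytic functions satisfy
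$$\sum_{k\ge0}s^k\,\Li_k(U)=(a_1\cdots a_r)^s\sum_{0<n_1<\cdots<n_r}\ \prod_{i=1}^r\frac{a_i^{n_i}}{(n_i+s)^{m_i}},$$
as one sees by termwise integration. The right hand side is multiplicative for the quasi-shuffle product, compare \cite{gon.mtm}. So the function $\Li_k(U*U')$ is a sum of products of iterated integrals of positive weight.

Now take $t=a_1$. Every entry of every correlator which occurs has the form $c$ or $ct$ with $c$ independent of $t$. So $\Li_k(U*U')$ is split, and we have just seen that its symbol is zero. We conclude by lemma (\ref{split}) and (\ref{vanish}), applied at $t=0$.
\end{proof}

Next we recall the results of Rudenko \cite[Theorems 1.1 and 1.2 and their proofs]{rudenko}. For $d\ge1$ and $k\ge0$ he defines an iterated integral $\QLi_{d,k}(y_0,\ldots,y_{2d+1})$ of weight $d+k$ on $M_{0,2d+2}$. It is a linear combination of correlators in the $y_i$, so it defines an element of $\caL_{d+k}(M_{0,2d+2})$. In the Hodge realization, modulo products, the following holds.

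\begin{enumerate}
\item[(R1)] Let $k=d$ or $k=d+1$. An iterated integral of weight $d+k$ with generic arguments is a linear combination of values of $\QLi_{d,k}$ at these arguments and $\infty$. Values at degenerate configurations are understood as limits.
\item[(R2)] The function $\QLi_{d,k}$ is a signed sum of functions $\Li_k(U)$ for words $U$ of degree $d$.
\end{enumerate}

The words in (R2) arise as follows. One cuts the polygon with vertices $0,\ldots,2d+1$ into $d$ quadrangles and roots the dual tree at the quadrangle with the side $(0,2d+1)$. The quadrangles are distributed over the letters of $U$ in a way which is monotone along the tree. A letter which receives $m$ quadrangles is $(a,m)$, where $a$ is the product of their cross-ratios, each with exponent $\pm1$. A quadrangle with vertices $0<b<c<e$ contributes the factor
\begin{equation}\label{cross}
\frac{(y_0-y_b)(y_c-y_e)}{(y_0-y_e)(y_c-y_b)}.
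\end{equation}

\begin{proposition}\label{half}
We have $\caP_n(F)=\caP_n^{\lceil n/2\rceil}$.
\end{proposition}

\begin{proof}
Let $k=\lceil n/2\rceil$ and $d=n-k$. We first show that (R2) holds in the group $\caL_n(\Q(y_0,\ldots,y_{2d+1}))$. Take $t=y_0$. The element $\QLi_{d,k}$ is split.

The quadrangles containing the vertex $0$ form a path which starts at the root. So a string of consecutive letters of $U$ receives a segment of this path, and the factors (\ref{cross}) of this segment telescope. Hence every product $a_i\cdots a_j$ has degree at most $1$ in $t$. It follows that $\Li_k(U)$ is split.

The two sides of (R2) have the same symbol, so by lemma (\ref{split}) it suffices to compare their specializations at $t=y_1$. There the cross-ratio of the quadrangle with the side $(0,1)$ vanishes, and all others are units. By (\ref{vanish}) each $\Li_k(U)$ specializes to zero. For the same reason the limit of $\QLi_{d,k}$ along the divisor $y_0=y_1$ vanishes in the Hodge realization. The corresponding stratum is a configuration variety, so lemma (\ref{special})(1) gives $\spe_{y_1}\QLi_{d,k}=0$. This proves (R2) in $\caL_n$.

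Consequently $\QLi_{d,k}$ and all its specializations lie in $\caP^k_n$. By lemma (\ref{special})(1) the identity (R1) is an identity on a configuration variety, so it holds in $\caL_n$. Hence iterated integrals with generic arguments lie in $\caP^k_n$. Every correlator is obtained from these by specialization.
\end{proof}

The last identity is a form of Zagier's formula in weight $4$, see \cite{gangl}. We give a proof which works in $\caL(F)$.

\begin{lemma}\label{zagier}
For $x,y\in F^\times$ we have $\Cor(0,0,y,1,x)+\Cor(0,0,y,1,x^{-1})\in\caP_4^3$.
\end{lemma}

\begin{proof}
Let $\varphi(t)=(t-1)^2/t$ and $X=\varphi^*[\varphi(x)]=[x]+[x^{-1}]-[0]$. For $D=u[0]+v[1]$ consider the cubic form
$$q(u,v)=\Cor(D,D,D,X,y)\in\caP_4/\caP_4^3.$$
It vanishes at $(1,0)$ and $(0,1)$. It vanishes at $(1,-1)$ by lemma (\ref{projection})(2) for the map $t/(t-1)$. It vanishes at $(-1,2)$ by the same lemma for $\varphi$, since $\varphi^*[0]=2[1]-[0]$. So $q$ has four zeros in $\PP^1(\Q)$, and therefore $q=0$.

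The coefficient of $u^2v$ is the value of $\Cor(-,y)$ on the sum of words $001X+010X+100X$. The shuffle product of $00$ and $1X$, minus the shuffle product of $0$ and $1X0$, equals
$$001X+010X+100X-1X00.$$
By lemma (\ref{projection})(1) we get $\Cor(1,X,0,0,y)\in\caP^3_4$. The summand $[0]$ of $X$ gives a correlator with three consecutive zeros. The claim now follows by cyclic symmetry.
\end{proof}

\section{Slopes and the cohomology of polylogarithms}\label{slopes}

We write $\oP=\oP(F)$. The filtration $\caP^k$ induces a filtration on $\oP$. In weight $d+k$ its $k$-th graded piece is spanned by the correlators $\Cor(0^k,x_0,\ldots,x_d)$ with $d\ge1$ and $x_0x_d\ne0$. After scaling these are the $C_k(U)$ with $U$ of degree $d$.

We filter this graded piece increasingly by the length of $U$. Let $G$ be the result of passing to the associated graded for both filtrations, and let $[U]_k\in G$ be the class of $C_k(U)$. We set $[U]_0=0$.

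Let $V$ be the vector space with basis the letters, and let $\theta$ be the involution of $V$ given by $\theta(a,m)=-(a^{-1},m)$. It acts on words letter by letter.

\begin{proposition}\label{graded}
Both filtrations are compatible with the cobracket. If $U$ has degree $d$, the following holds in $G$.
\begin{enumerate}
\item $\delta[U]_k=-\sum_{U=U'U''}\sum_{k'+k''=k}[U']_{k'}\wedge[U'']_{k''}$.
\item The map $U\mapsto[U]_k$ vanishes on shuffle products.
\item $[\theta U]_k=(-1)^{d+k}[U]_k$.
\item $[U]_k=0$ for $k<d$.
\item $[(b,1)(a,1)]_2+[(b,1)(a^{-1},1)]_2=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We apply (\ref{cobracket}) to $\Cor(0^k,x_0,\ldots,x_d)$, $k\ge1$. A term is given by an entry and a gap between two neighbouring entries. We call the gaps between $x_i$ and $x_{i+1}$ inner, and the remaining $k+1$ gaps outer. There are four cases.

If the entry belongs to the string $0^k$ and the gap is outer, then one factor has only zeros as entries and vanishes.

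If the entry belongs to $0^k$ and the gap is inner, then the two factors contain strings of zeros whose lengths add up to $k+1$.

If the entry is $x_j$ and the gap is inner, then one factor contains $0^k$. The other lies in $\caP^1$ or has weight one. So the total filtration in $\Lambda^2\oP$ is again at least $k+1$.

If the entry is $x_j$ and the gap is outer, then the term is
$$\Cor(0^{k''},x_j,\ldots,x_d)\wedge\Cor(0^{k'},x_0,\ldots,x_j),\qquad k'+k''=k.$$
It vanishes in $\Lambda^2\oP$ for $j=0$ and $j=d$, and it has total filtration at least $k+1$ if $x_j=0$. The remaining terms give the sum in (1). This proves the compatibility of both filtrations, and (1).

Part (2) follows from lemma (\ref{stuffle}), since merged words are shorter.

For (3) we apply lemma (\ref{projection})(2) to $\varphi(t)=1/t$. It replaces an entry $[x]$ with $x\ne0$ by $[x^{-1}]-[0]$, and an entry $[0]$ by $-[0]$. If $U$ has length $r$, then $C_k(U)$ has $k+d-r$ zero entries. A term in which a non-zero entry has become zero lies in $\caP^{k+1}$ or belongs to a shorter word. So inverting all $a_i$ multiplies $[U]_k$ by $(-1)^{k+d-r}$, which is (3).

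Parts (4) and (5) are proposition (\ref{half}) and lemma (\ref{zagier}).
\end{proof}

Deconcatenation formulas of the type (1) also appear in \cite{rudenko} and \cite{CGRR}. We will combine (1) with the following dual form of the Shirshov--Witt theorem.

\begin{lemma}\label{witt}
Let $V$ be positively graded and let $\coLie(V)\to H$ be a surjection of graded Lie coalgebras. Then $H^p(H)=0$ for $p\ge2$.
\end{lemma}

\begin{proof}
The induced map from the tensor coalgebra $T^c(V)$ to the coenveloping Hopf algebra $U^c(H)$ is surjective. By \cite[Section 4]{MM} it follows that $T^c(V)$ is a cofree $U^c(H)$-comodule. Hence
$$0\to\Q\to T^c(V)\to T^c(V)\otimes V\to0$$
is a cofree resolution of length one.
\end{proof}

Write $V=V^+\oplus V^-$ for the eigenspace decomposition under $\theta$. The Lie coalgebra $\coLie(V)$ is bigraded by the degree $d$ and the number $o$ of factors from $V^-$. We filter $G$ increasingly by $o$ and call the associated graded Lie coalgebra $G'$. Then $G'=\bigoplus G'_{d,k,o}$, and $U\mapsto[U]_k$ induces surjections
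$$\pi_k\colon\coLie(V)_{d,o}\to G'_{d,k,o}.$$
Formula (1) of proposition (\ref{graded}) still holds in $G'$. The piece $G'_{d,k,o}$ has weight $d+k$. We define its {\em vector} and its {\em slope} by
$$v=(d,\,k-d-o)\in\mathbb R^2,\qquad\mu=\frac{k-d-o}{d}.$$
Let $G'_\mu$ be the sum of the pieces of slope $\mu$. We equip it with the part of the cobracket which takes values in $\Lambda^2G'_\mu$.

\begin{lemma}\label{one-slope}
Each $G'_\mu$ is a Lie coalgebra with $H^p(G'_\mu)=0$ for $p\ge2$.
\end{lemma}

\begin{proof}
Put $k(d,o)=d+o+\mu d$. Define a map $\coLie(V)\to G'_\mu$ in bidegree $(d,o)$ as $\pi_{k(d,o)}$ if $k(d,o)$ is a non-negative integer, and as zero otherwise. It is surjective. Since $k(d,o)$ is additive, proposition (\ref{graded})(1) shows that it commutes with the cobrackets. Now apply lemma (\ref{witt}).
\end{proof}

\begin{lemma}\label{few-slopes}
The coalgebra $G'_\mu$ is concentrated in weights $\ge2$ if $\mu=0$, in weights $\ge4$ if $\mu=2$, and in weights $\ge6$ otherwise.
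\end{lemma}

\begin{proof}
If $G'_{d,k,o}\ne0$, then $0\le o\le d\le k$ and $o\equiv d+k$ modulo $2$, by parts (3) and (4) of proposition (\ref{graded}). In weights $\le5$ this leaves the following possibilities.
$$
\begin{array}{c|ccccccc}
(d,k,o)&(1,1,0)&(1,2,1)&(2,2,0)&(2,3,1)&(1,3,0)&(1,4,1)&(2,2,2)\\\hline
\text{weight}&2&3&4&5&4&5&4\\
\text{slope}&0&0&0&0&2&2&-1
\end{array}
$$
The degree one part of $V^-$ is spanned by the elements $(a,1)+(a^{-1},1)$. So $G'_{2,2,2}=0$ by part (5) of the proposition.
\end{proof}

\begin{proof}[Proof of theorem (\ref{polylog})]
All filtrations used so far are finite in each weight. So $H^p(\oP)_n$ is a subquotient of $H^p(G')_n$.

We filter the Chevalley--Eilenberg complex $\Lambda^*G'$ once more. To a wedge product of homogeneous elements with vectors $v_1,\ldots,v_p$ we assign the sum of the Euclidean norms $|v_1|+\cdots+|v_p|$. This takes finitely many values in each weight. The differential replaces a vector $v$ by two vectors with sum $v$. By the triangle inequality the sum of the norms does not decrease, and it is unchanged exactly if the two vectors have the same slope. So the associated graded complex is $\bigotimes_\mu\Lambda^*G'_\mu$.

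By lemma (\ref{one-slope}) and the K\"unneth formula its $p$-th cohomology is
$$\bigoplus_{\mu_1<\cdots<\mu_p}H^1(G'_{\mu_1})\otimes\cdots\otimes H^1(G'_{\mu_p}).$$
For $p\ge2$ lemma (\ref{few-slopes}) shows that this is concentrated in weights $\ge2+4+6(p-2)$. For $p\le1$ there is nothing to prove.
\end{proof}

\section{The rank filtration}\label{rank}

Let $\oA=A(F)\otimes_{\Sym(F^\times_\Q[-1])}\Q$ be the algebra obtained from $A(F)$ by killing weight one. It has the same indecomposables as $A(F)$ in weights $\ge2$. This section is devoted to the following statement.

\begin{proposition}\label{hurewicz}
Let $n\ge2$. The canonical map $H^j(\oA(n))\to H^{j-1}(L_n(F))$ is zero for $j\ge2$. For $j=1$ its image lies in $\caP_n(F)$.
\end{proposition}

We first recall the rank filtration of \cite{rognes} in a form which is natural in the ring. Until the proof of the proposition we use homological degrees.

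For a ring $R$ consider the simplicial groupoid of flags $0=W_0\subset\cdots\subset W_q$ of finitely generated free $R$-modules with free quotients. Direct sum extends it to a $\Gamma$-space, whose value on a finite set $S$ with a base point added consists of $S$-tuples of flags. Let $\caK(R)$ be the rationalization of the associated spectrum, desuspended once. This is the rational $K$-theory of free modules.

Tensoring with free modules of rank one makes $\caK(R)$ a module over the algebra $\Lambda(R)=C_*(BR^\times)$. There is a $\Lambda(R)$-linear map $\caK(R)\to K(R)_\Q$, which is an equivalence for fields. The tuples of total rank $\le m$ define $\Lambda(R)$-modules $\caK_m(R)$ with colimit $\caK(R)$.

For a free module $W$ let $D(W)$ be the normalized reduced chain complex of the pointed simplicial set of flags ending in $W$. In degree $q$ it has a basis consisting of the strictly increasing flags of length $q$. Direct sum of flags makes $D$ an augmented commutative algebra for the tensor product
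$$(X\otimes Y)(W)=\bigoplus_{W=W'\oplus W''}X(W')\otimes Y(W'').$$
Let $C=\Ind(D)[1]$ be its Harrison complex, that is, its reduced bar construction modulo shuffles. If $W$ has rank $m$, then $C(W)$ is concentrated in degrees $\le2m$. In degree $2m$ it is spanned by the words $[\ell_1|\cdots|\ell_m]$ of lines with $W=\bigoplus\ell_i$, modulo shuffles without signs. We write $\St^\infty(W)$ for the cycles of degree $2m$.

\begin{lemma}\label{layers}
For $m\ge1$ there is a natural equivalence
$$\caK_m(R)/\caK_{m-1}(R)\simeq C(R^m)_{h\GL_m(R)}[-2].$$
\end{lemma}

\begin{proof}
After taking chains, the rank $m$ layer of our $\Gamma$-space sends $S$ to the homotopy orbits $D^{\otimes S}(R^m)_{h\GL_m(R)}$. The spectrum associated to the $\Gamma$-module $S\mapsto D^{\otimes S}$ is $\Ind(D)=C[-1]$, see \cite{pirashvili}.
\end{proof}

The next two lemmas are variants of results of \cite{MNP}, \cite{GKRW}, \cite{CRR} and \cite{KRS1}. We include proofs because we need to know over which rings the generators are defined.

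\begin{lemma}\label{steinberg}
Let $W$ be a vector space of dimension $m\ge1$ over a field.
\begin{enumerate}
\item The homology of $C(W)$ is concentrated in degree $2m$. Let $h\ne0$ be a linear form on $W$, and let $p_h$ discard the words containing a line in $\ker h$. Then $p_h$ maps $\St^\infty(W)$ isomorphically onto the span of the remaining words.
\item Let $w=(w_1,\ldots,w_m)$ be a basis. Let $h$ be the form with $h(w_i)=1$, and put $c(w)=p_h^{-1}[w_1|\cdots|w_m]$. Then $c(w)$ only involves the lines spanned by the $w_i$ and the $w_i-w_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work with algebras graded by the subspaces of $W$. By the Solomon--Tits theorem $D$ is quasi-isomorphic to its algebra $\St$ of top cycles. Let $H=\ker h$, and let $\St_H\subset\St$ be the part supported on the subspaces of $H$. For $W'\not\subset H$ the usual inductive proof of that theorem gives
$$\St(W')=\bigoplus_{\ell\subset W',\ \ell\not\subset H}\St(W'\cap H)\cdot[\ell].$$
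So $\St$ is a free $\St_H$-module on $\Q\oplus N$, where $N$ is spanned by the lines outside $H$. Hence $\St\otimes_{\St_H}\Q$ is the algebra $\Q\oplus N$ with zero product on $N$. In the exact triangle
$$\Ind(\St_H)\to\Ind(\St)\to\Ind(\Q\oplus N)$$
the first term vanishes on $W$, and the second map is $p_h$. This proves (1).

For (2) we apply the same argument to the subalgebra $\St'$ generated by the lines $[w_i]$ and $[w_i-w_j]$, and to its subalgebra $\St'_H$ generated by the $[w_i-w_j]$. The relation $[w_i][w_j]=[w_i-w_j]([w_j]-[w_i])$ shows that $1$ and the $[w_i]$ generate $\St'$ over $\St'_H$. They do so freely by the first part. So there is a cycle in the Harrison complex of $\St'$ which projects to $[w_1|\cdots|w_m]$. By (1) it equals $c(w)$.
\end{proof}

The formula for $c(w)$ obtained over $\Q$ defines a cycle $c(w)\in\St^\infty(R^m)$ for every ring $R$ and every basis $w$ of $R^m$.

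\begin{lemma}\label{connective}
Let $m\ge2$. The homology of $\caK_m(F)/\caK_{m-1}(F)$ vanishes in degrees $\le2m-2$. In degree $2m-1$ it is spanned by classes which are pulled back along $F$-points of the varieties $\Conf_r$.
\end{lemma}

\begin{proof}
By lemmas (\ref{layers}) and (\ref{steinberg}) the homology in degree $2m-2+i$ is the group $H_i(\GL_m(F),\St^\infty(F^m))$. For a ring $R$ let $P(R)$ be the vector space spanned by the ordered bases of $R^m$. It is a free $\Q[\GL_m(R)]$-module of rank one. Let $\Rel(R)$ be the kernel of $c\colon P(R)\to\St^\infty(R^m)$. Then $H_1$ and $H_0$ of $\GL_m(R)$ with coefficients in $P(R)/\Rel(R)$ are the kernel and the cokernel of the augmentation
$$\epsilon\colon\Rel(R)_{\GL_m(R)}\to\Q.$$
For $R=F$ the map $c$ is onto. The sum of the shuffles of two non-empty parts of the standard basis is a relation which is defined over $\Q$, and $\epsilon$ does not vanish on it. So $H_0=0$.

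Using this relation we can correct any other one so that it lies in $\ker\epsilon$. It remains to show that $\Rel(F)_{\GL_m(F)}$ is spanned by relations defined over the varieties $\Conf_r$.

Fix $h\ne0$. For a basis $w$ write $p_hc(w)=\sum_\alpha n_\alpha[w^\alpha]$, where the bases $w^\alpha$ are scaled so that $h$ takes the value $1$ on their members. By lemma (\ref{steinberg})(1) the space $\Rel(F)$ is spanned by shuffle relations and by the elements $w-\sum n_\alpha w^\alpha$. Up to the action of $\GL_m(F)$ we can assume that $w$ is the standard basis, at the cost of changing $h$.

Put $w_0=0$ and $x_i=h(w_i)$. By lemma (\ref{steinberg})(2) the members of the $w^\alpha$ have the form $(w_i-w_j)/(x_i-x_j)$ with $x_i\ne x_j$. So the element in question lifts to $P(\Conf_r)$, where $r$ is the number of distinct $x_i$. The lift is a relation, because by the same argument it is one over the function field of $\Conf_r$.
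\end{proof}

Now fix $n\ge2$. Let $\widetilde L_n(R)$ be the cone of $L_n(\Q)\to L_n(R)$. We call a functor from rings to complexes {\em small} if it is obtained by colimits and shifts from the functors $R\mapsto\Q[Y(R)]$, where $Y$ is a product of affine spaces and groups $\GL_m$ with $m<n$.

\begin{lemma}\label{small}
Every natural transformation from a small functor to a shift of $\widetilde L_n$ is null-homotopic.
\end{lemma}

\begin{proof}
By the Yoneda lemma it suffices to see that $\widetilde L_n(Y)\simeq0$ for $Y$ as above. The algebra $A(\GL_m)$ is free over $A(\Q)$ on generators of weights $1,\ldots,m$, see \cite{pushin}. By homotopy invariance and the K\"unneth formula for Tate motives, $A(Y)$ is free over $A(\Q)$ on generators of weights less than $n$.
\end{proof}

\begin{proof}[Proof of proposition (\ref{hurewicz})]
Set $\oK=\caK\otimes_\Lambda\Q$ and $\oK_m=\caK_m\otimes_\Lambda\Q$. By (\ref{chern}) we have natural maps
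$$\oK\to K_\Q\otimes_\Lambda\Q\to\Ind(K_\Q\otimes_\Lambda\Q)\simeq\mathrm{cone}\Bigl(\Ind(\Lambda)\to\bigoplus_{m\ge1}L_m[2m-1]\Bigr).$$
The functor $\Ind(\Lambda)$ is built from split tori, so it is small. By lemma (\ref{small}) the projection from the sum to $\widetilde L_n[2n-1]$ extends to the cone. We obtain a natural map
$$\chi\colon\oK\to\widetilde L_n[2n-1].$$

The automorphism group of a tuple of flags of total rank less than $n$ is a product of parabolic subgroups of groups $\GL_m$ with $m<n$. As a variety it is a product of affine spaces and such general linear groups. Resolving classifying spaces and the tensor product over $\Lambda$ by bar constructions, we see that $\oK_{n-1}$ is small. So $\chi$ factors naturally through $\oK/\oK_{n-1}$.

Now we evaluate at $F$. The algebra $\Lambda(F)$ is connected, so tensoring a bounded below module with $\Q$ over it does not change the lowest homology group. By lemma (\ref{connective}) the complex $(\oK/\oK_{n-1})(F)$ has no homology in degrees $\le2n-2$. Its homology in degree $2n-1$ is spanned by pullbacks from the varieties $\Conf_r$. Hence $\chi$ vanishes on $H_{2n-j}(\oK(F))$ for $j\ge2$. For $j=1$, naturality and the last paragraph of section (\ref{prelim}) show that its image lies in the image of $\caP_n(F)$ in $\caL_n(F)/\caL_n(\Q)$.

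It remains to identify $\chi$ at $F$. The algebra $\Lambda(F)$ is free on $F^\times_\Q[1]$. So its map to $K(F)_\Q$ is determined by its effect on $K_1$, which has pure weight one. Therefore $\oK(F)\simeq\bigoplus_m\oA(m)[2m]$. On the summand $H^j(\oA(n))$ of $H_{2n-j}(\oK(F))$ the map $\chi$ is the map of the proposition, followed by the map to $H^{j-1}(\widetilde L_n(F))$. The claim follows, since $L_n(\Q)$ is concentrated in degree $0$ and $\caL_n(\Q)=\caP_n(\Q)$.
\end{proof}

\section{Induction on the weight}\label{induction}

Let $\Sym(E)$ be a minimal model of $A(F)$. Then $E(1)=F^\times_\Q$ sits in degree $1$, and $\oA$ is modelled by the quotient by the ideal generated by $E(1)$. For $m\ge2$ we regard $\caP_m(F)$ as a subspace of $E(m)^1=\caL_m(F)$, and we choose a graded complement $N(m)$ of it in $E(m)$.

Fix $n\ge2$. Let $M\subset\oA$ be the subalgebra generated by $E(2),\ldots,E(n-1)$. Let $\oP_{<n}$ and $N_{<n}$ be the parts of $\oP$ and $N$ in weights $2,\ldots,n-1$.

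\begin{lemma}\label{spectral}
The complex $M(n)$ has a finite filtration whose associated graded complex has as its cohomology the weight $n$ part of $H^*(\oP_{<n})\otimes\Sym(N_{<n})$.
\end{lemma}

\begin{proof}
As a graded algebra $M=\Lambda^*\oP_{<n}\otimes\Sym(N_{<n})$. We first filter by the number of factors. This leaves the quadratic part of the differential, which on $\oP_{<n}$ is the cobracket. When it is applied to a factor from $N$, it either lowers the total weight of the factors from $N$, or it preserves this weight and raises their number. After filtering by these two quantities only the differential of $\Lambda^*\oP_{<n}$ remains.
\end{proof}

We note that $H^p(\oP_{<n})_a=H^p(\oP)_a$ if $a<n$, and also if $a=n$ and $p\ge3$.

\begin{proposition}\label{bound}
For $n\ge2$ we have $N(n)^j=0$ whenever $j>n/6$.
\end{proposition}

\begin{proof}
We assume the claim in all weights less than $n$. The sequence $0\to M(n)\to\oA(n)\to E(n)\to0$ gives exact sequences
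\begin{equation}\label{whitehead}
H^j(\oA(n))\to E(n)^j\overset{d}{\to}H^{j+1}(M(n)).
\end{equation}

Let first $j\ge2$, so that $N(n)^j=E(n)^j$. By proposition (\ref{hurewicz}) the map $d$ in (\ref{whitehead}) is injective. Suppose $E(n)^j\ne0$. By lemma (\ref{spectral}) there are $p$ and $a$ such that $H^p(\oP_{<n})_a\ne0$ and $\Sym(N_{<n})$ is non-zero in weight $n-a$ and degree $j+1-p$. The induction hypothesis gives $j+1-p\le(n-a)/6$. If $a=n$ then $p=j+1\ge3$. So in all cases $H^p(\oP)_a\ne0$, and theorem (\ref{polylog}) gives $p\le a/6+1$. Adding the two inequalities we get $j\le n/6$.

It remains to show that $E(n)^1=\caP_n(F)$ for $n\le5$. By induction $N_{<n}$ is then the space of all generators of $M$ of degree $\le0$, and the other generators have degree $1$. The ideal $I\subset M$ generated by $N_{<n}$ is stable under $d$, because a decomposable monomial of degree $\le1$ has a factor of degree $\le0$. The quotient $M/I$ is the complex $\Lambda^*\oP_{<n}$.

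The filtration of lemma (\ref{spectral}) restricts to $I(n)$. A contribution to $H^2(I(n))$ would require $H^p(\oP)_a\ne0$ with $p\ge2$ and $a\le3$, which is impossible. So $H^2(M(n))$ injects into $H^2(\oP_{<n})_n$. The latter is the space of $2$-cocycles of weight $n$ in $\Lambda^2\oP$. By theorem (\ref{polylog}) it equals $\delta\caP_n(F)$.

Thus for $x\in E(n)^1$ there is $y\in\caP_n(F)$ such that $d(x-y)$ vanishes in $H^2(M(n))$. By (\ref{whitehead}) the element $x-y$ comes from $H^1(\oA(n))$. By proposition (\ref{hurewicz}) it lies in $\caP_n(F)$.
\end{proof}

\begin{proof}[Proof of theorem (\ref{main})]
The assertions are clear in weight $1$. For $n\ge2$ and $i>0$ we have $H^i(L_n(F))=N(n)^{i+1}$, and $\caL_n(F)/\caP_n(F)\cong N(n)^1$. So the assertions on $L_n(F)$ are proposition (\ref{bound}).

The cohomology of $B(F)$ is the free graded commutative algebra on $H^*(L(F))$. A monomial of degree $i>0$ contains generators of positive degrees $i_1,\ldots,i_s$ with $s\ge1$ and $\sum i_b\ge i$. Its weight is therefore at least $\sum6(i_b+1)\ge6(i+1)$.
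\end{proof}

\begin{proof}[Proof of theorem (\ref{ext})]
Under the hypothesis $E$ is concentrated in degrees $\ge1$. The subalgebra $A_1$ generated by $E^1$ is the Chevalley--Eilenberg complex of $\caL(F)$, and the map in question is $H^j(A_1(n))\to H^j(\Sym(E)(n))$, see \cite[Part IV]{KM}.

By theorem (\ref{main}) a generator of degree $e\ge2$ has weight at least $6e$. For such a generator the weight is at least $12$ and exceeds the degree by at least $10$. For every other generator the weight is at least the degree. So the complex $\Sym(E)(n)/A_1(n)$ is zero for $n\le11$, and in general it is concentrated in degrees $\le n-10$. This gives the first assertion.

If $q=2n-j\le20$ and $n\ge12$, then $j\ge n-8$. This gives the second.
\end{proof}

\section{Examples}

\subsection{Local fields and function fields}

Theorem (\ref{main}) applies to $\Q_p$ and its finite extensions, and to the function field of any variety over $\Q$ or $\mathbb C$. For these fields $H^2(F,\Q(2))$ is in general non-zero, so the argument used for number fields is not available. The theorem says that up to weight $11$ the minimal model of $A(F)$ nevertheless has no generators above degree $1$. Generators of degree $2$ can only occur from weight $12$ on, and generators of degree $3$ from weight $18$ on.

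\subsection{Groups near Milnor $K$-theory}

Suppose $F$ satisfies the hypothesis of theorem (\ref{ext}). Then
$$K^{(n)}_{n+r}(F)_\Q\cong\Ext^{n-r}_{\MTM(F)}(\Q(0),\Q(n))\qquad\text{for }0\le r\le8\text{ and all }n.$$
The case $r=0$ is Milnor $K$-theory. So formula (\ref{beilinson}) holds in every weight for the nine highest cohomological degrees.

\subsection{The first remaining case}

Take $n=12$ and $j=2$ in the proof of proposition (\ref{bound}). Both inequalities used there must then be equalities, so $(p,a)$ is $(3,12)$ or $(2,6)$. Hence $H^1(L_{12}(F))$ is a subquotient of
$$H^3(\oP)_{12}\ \oplus\ H^2(\oP)_6\otimes\bigl(\caL_6(F)/\caP_6(F)\bigr).$$
The first summand comes from three classes of different slopes, of weights $2$, $4$ and $6$. We do not know whether it vanishes for every field.

\begin{thebibliography}{99}

\bibitem{BD} A.~Beilinson and P.~Deligne, Interpr\'etation motivique de la conjecture de Zagier reliant polylogarithmes et r\'egulateurs, in {\em Motives}, Proc. Sympos. Pure Math. 55, Part 2, 1994.

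\bibitem{BK} S.~Bloch and I.~Kriz, Mixed Tate motives, {\em Ann. of Math.} 140 (1994).

\bibitem{bolbachan} V.~Bolbachan, On Goncharov's conjecture in next to Milnor degree, preprint, 2024.

\bibitem{borel} A.~Borel, Stable real cohomology of arithmetic groups, {\em Ann. Sci. \'Ecole Norm. Sup.} 7 (1974).

\bibitem{CGRR} S.~Charlton, H.~Gangl, D.~Radchenko and D.~Rudenko, On the Goncharov depth conjecture and polylogarithms of depth two, {\em Selecta Math.} 30 (2024).

\bibitem{CMRR} S.~Charlton, A.~Matveiakin, D.~Radchenko and D.~Rudenko, The Hopf algebra of formal multiple polylogarithms, arXiv:2411.15071.

\bibitem{CRR} S.~Charlton, D.~Radchenko and D.~Rudenko, Multiple polylogarithms and the Steinberg module, preprint, 2025.

\bibitem{CD} D.-C.~Cisinski and F.~D\'eglise, {\em Triangulated categories of mixed motives}, Springer, 2019.

\bibitem{DG} P.~Deligne and A.~Goncharov, Groupes fondamentaux motiviques de Tate mixte, {\em Ann. Sci. \'Ecole Norm. Sup.} 38 (2005).

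\bibitem{GKRW} S.~Galatius, A.~Kupers and O.~Randal-Williams, $E_\infty$-cells and general linear groups of infinite fields, arXiv:2005.05620.

\bibitem{gangl} H.~Gangl, Multiple polylogarithms in weight 4, preprint, 2016.

\bibitem{gon.free} A.~Goncharov, Polylogarithms and motivic Galois groups, in {\em Motives}, Proc. Sympos. Pure Math. 55, Part 2, 1994.

\bibitem{gon.mtm} A.~Goncharov, Multiple polylogarithms and mixed Tate motives, arXiv:math/0103059.

\bibitem{gon.cor} A.~Goncharov, Hodge correlators, {\em J. Reine Angew. Math.} 748 (2019).

\bibitem{KM} I.~Kriz and J.~P.~May, {\em Operads, algebras, modules and motives}, Ast\'erisque 233, 1995.

\bibitem{KRS1} A.~Kupers, D.~Rudenko and I.~Sierra, The Goncharov Lie coalgebra of a field, arXiv:2606.23863.

\bibitem{KRS2} A.~Kupers, D.~Rudenko and I.~Sierra, Mixed Tate motives over number fields, arXiv:2608.26392.

\bibitem{levine.van} M.~Levine, Tate motives and the vanishing conjectures for algebraic $K$-theory, in {\em Algebraic $K$-theory and algebraic topology}, Kluwer, 1993.

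\bibitem{levine.pi1} M.~Levine, Tate motives and the fundamental group, in {\em Cycles, motives and Shimura varieties}, Tata Inst. Fund. Res., 2010.

\bibitem{malkin} N.~Malkin, Shuffle relations for Hodge and motivic correlators, preprint, 2020.

\bibitem{MNP} J.~Miller, R.~Nagpal and P.~Patzt, Stability in the high-dimensional cohomology of congruence subgroups, {\em Compos. Math.} 156 (2020).

\bibitem{MM} J.~Milnor and J.~Moore, On the structure of Hopf algebras, {\em Ann. of Math.} 81 (1965).

\bibitem{pirashvili} T.~Pirashvili, Hodge decomposition for higher order Hochschild homology, {\em Ann. Sci. \'Ecole Norm. Sup.} 33 (2000).

\bibitem{pushin} O.~Pushin, Higher Chern classes and Steenrod operations in motivic cohomology, {\em $K$-Theory} 31 (2004).

\bibitem{rognes} J.~Rognes, A spectrum level rank filtration in algebraic $K$-theory, {\em Topology} 31 (1992).

\bibitem{rudenko} D.~Rudenko, On the Goncharov depth conjecture and a formula for volumes of orthoschemes, {\em J. Amer. Math. Soc.} 36 (2023), arXiv:2012.05599.

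\bibitem{spitzweck.per} M.~Spitzweck, Periodizable motivic ring spectra, preprint, 2009.

\end{thebibliography}

\end{document}
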